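\documentclass[a4paper,twoside,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On the Oka principle with growth]
{On the Oka principle for entire functions of finite order}
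\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely generated projective modules over the ring of
entire functions of finite order on $\C^n$ are free. It follows that a
Hermitian holomorphic vector bundle on $\C^n$ whose curvature grows
polynomially has a global frame of finite order. This is the Oka
principle with growth of Griffiths and Cornalba for affine space, in
every rank and dimension. A main step is a theorem of Bernstein-Walsh
type for maps into $\SL_r(\C)$: such a map is approximated within
$\varepsilon$ by polynomial matrices of determinant one whose degree is
a power of $\log(1/\varepsilon)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\VV=\C^n$. In his work on the Laplace transform,
D'Agnolo~\cite{DA14} attached a subanalytic sheaf of holomorphic
functions with exponential growth to each continuous function
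$f\colon\VV\to\R$ which is subanalytic up to infinity. Its global
sections are the entire functions dominated by $(1+|z|)^m e^{f(z)}$
for some $m$. As $f$ varies, these Paley-Wiener spaces fill up the ring
\[
\E=\{\varphi\in\mathcal O(\VV)\colon \exists k,\ \forall z,\
|\varphi(z)|\leq\exp((2+|z|)^k)\}
\]
of entire functions of finite order.

Linear problems over $\E$ are handled by $L^2$ estimates. We are
concerned with the basic non linear one, namely the classification of
vector bundles. On both sides of $\E$ the answer is known. Algebraic
vector bundles on $\VV$ are trivial by the theorem of
Quillen~\cite{Qui76} and Suslin~\cite{Sus76}, and holomorphic ones are
trivial by the Oka principle of Grauert~\cite{Gra58}.
Griffiths~\cite{Gri72} and Cornalba-Griffiths~\cite{CG75} asked whether
the Oka principle on a smooth affine variety holds with finite order
growth. They proved it for line bundles, and they constructed sections
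of finite order for bundles of higher rank. In one variable,
trivializations with bounds were obtained by
Berndtsson-Rosay~\cite{BR03}. We know of no published proof of the
principle for bundles of arbitrary rank on $\VV$ when $n\geq2$.

Our main result (Theorem~\ref{thm:main}) settles the case of affine
space:
\begin{equation}\label{eq:main}
\textit{Every finitely generated projective $\E$-module is free.}
\end{equation}
Here are three of its consequences.

\smallskip\noindent(i)
A Hermitian holomorphic vector bundle on $\VV$ with polynomially
bounded curvature has a holomorphic frame which is of finite order
together with its dual frame.

\smallskip\noindent(ii)
Let $f_1,\dots,f_m\in\E$, $m\geq 2$, satisfy
$\sum|f_i(z)|\geq\exp(-(2+|z|)^k)$. Then $(f_1,\dots,f_m)$ is the first
row of a matrix in $\SL_m(\E)$.

\smallskip\noindent(iii)
A smooth algebraic subvariety of $\VV$ of codimension two, whose
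canonical bundle is topologically trivial, is the complete intersection
of two entire functions of finite order.

\medskip

Let us explain where the difficulty lies. The classical proofs of the
Oka principle rest on a Runge theorem for maps $g$ into a Lie group.
One writes $g$ as a product of maps close to the identity and
approximates each factor. If $\|g\|\leq e^L$, this takes exponentially
many factors, and the outcome has doubly exponential size. For line
bundles one can pass to logarithms, but in higher rank one cannot. We
prove the following (Theorem~\ref{thm:approx}), where $C$ depends only
on $n$ and $r$:

\smallskip
\emph{Let $L\geq2$, and let $g$ be a holomorphic map from the unit
polydisc to $\SL_r(\C)$ with $\|g\|\leq e^L$. Then there is a polynomial
map $G\colon\VV\to\SL_r(\C)$ of degree at most $L^C$ such that
$\|G-g\|\leq e^{-L}$ on the polydisc of radius $1/4$.}
\smallskip

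\noindent
Without the bound on the degree this is well known
(see~\cite{For06} for more general targets). We also prove a companion
result (Theorem~\ref{thm:triv}): a holomorphic idempotent matrix of norm
at most $e^L$ has, on a smaller polydisc, a trivialization of norm at
most $\exp(L^C)$.

The two proofs follow the same scheme. We first solve the problem on
balls of radius $L^{-C}$, and then enlarge the domain one variable at a
time. At each step, polynomially many local solutions are multiplied
together to give a solution on a circle. The circle is then filled in by
an algebraic construction. The number of steps is bounded in terms of
$n$, and this keeps all exponents finite.

Several ingredients come from elsewhere. The algebraic constructions are
quantitative forms of the finite section method for Wiener-Hopf
factorization~\cite{GF74}, and of Horrocks' theorem~\cite{Hor64}
combined with the patching argument of Quillen, Suslin and Vaserstein
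(see~\cite{Lam06}, and~\cite{FG90} for its effective use over polynomial
rings). Clearing a denominator $q$ by the substitution
$\zeta\mapsto q^k\zeta$ is part of that argument. Finding a circle far
from a hypersurface by a volume estimate is an idea of Binyamini and
Novikov~\cite{BN17,Bin19}. Lemma~\ref{lem:chain} is a polynomial version
of the fragmentation of isotopies used in differential topology.

We do not treat general affine varieties, for which the question
of~\cite{CG75} is left open here. Nor do we compute the exponent $C$.
Some loss of growth cannot be avoided, by Remark~\ref{rem:type}.

\medskip

The sections are arranged in the following way.

Section~\ref{se:growth} fixes our conventions on bounds and recalls
Skoda's division theorem.

Section~\ref{se:circles} contains two lemmas on circles, which serve in
both halves of the paper.

Section~\ref{se:birk} shows how to pass from an approximation on a
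circle to an approximation on a disc. This yields the approximation
theorem in Section~\ref{se:approx}.

Section~\ref{se:horr} shows how to pass from a trivialization on a
circle to a trivialization on a disc. This yields triviality with bounds
on polydiscs in Section~\ref{se:poly}.

In Section~\ref{se:affine} the two results are combined to prove
\eqref{eq:main}, and Section~\ref{se:appl} gives the applications.

\section{Exponential growth}\label{se:growth}

We collect here the language in which all estimates will be stated.

\medskip

Denote by $\DD$ the closed unit disc, by $\TT$ the unit circle, and by
$\Delta^n_R$ the closed polydisc of radius $R$ centered at $0\in\C^n$. A
function is holomorphic on a compact set if it is so on a neighborhood.
Matrices carry the operator norm, $\adj$ is the adjugate matrix, and
$\SL_r=\SL_r(\C)$.

\begin{notation}
Throughout, $L\geq2$ is a real parameter. The letters $C$ and $c$ denote
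positive constants which may change from line to line. Up to
Section~\ref{se:poly} they depend only on the number of variables, on
the dimensions of the given matrices, and on the constants implicit in
the hypotheses.
\begin{itemize}
\item[(i)] A quantity is \emph{polynomially bounded} if it is at most
$L^C$. A function is \emph{moderate} if its norm is at most $\exp(L^C)$.
\item[(ii)] A Laurent polynomial with matrix coefficients has
\emph{size} at most $D$ if its monomials $z^\alpha$ satisfy
$\sum|\alpha_i|\leq D$, and the norms of its coefficients add up to at
most $e^D$. It is \emph{moderate} if its size is polynomially bounded.
We allow the coefficients to depend holomorphically on parameters, with
uniform bounds.
\end{itemize}
\end{notation}

The size of a product is at most the sum of the sizes. Sums and products
of polynomially many moderate polynomials are moderate, and so are
determinants of polynomially bounded order with moderate entries.
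Substitution and Euclidean division by a monic moderate polynomial also
preserve moderation. A statement proved for data bounded by $e^L$
applies to moderate data, since $L$ may be replaced by $L^C$.

\begin{definition}
Two holomorphic idempotent matrices $p,p'$ are \emph{moderately
equivalent}, written $p\sim p'$, if there are moderate holomorphic
matrices $U,U'$ with $UU'=p$ and $U'U=p'$. An idempotent $p$ of rank $r$
is \emph{moderately trivial} if $p\sim 1_r$.
\end{definition}

Multiplying the matrices involved, one sees that a chain of polynomially
many equivalences, with uniform bounds, is an equivalence.

Recall the following case of Skoda's theorem~\cite{Sko72}. Let
$\Omega\subset\C^m$ be pseudoconvex, $\psi$ plurisubharmonic, and
$f=(f_1,\dots,f_k)$ holomorphic on $\Omega$. If the right hand side
below is finite, there is a holomorphic $h=(h_1,\dots,h_k)$ with
\[
\sum h_if_i=1,\qquad
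\int_\Omega|h|^2|f|^{-4m}e^{-\psi}\leq 2\int_\Omega|f|^{-4m-2}e^{-\psi}.
\]
With the mean value inequality this gives the next lemma. Its second
part is due to H\"ormander~\cite{Hor67}.

\begin{lemma}\label{lem:corona}
\begin{itemize}
\item[(i)] Let $f_i$ be polynomially many moderate holomorphic functions
on $\Delta^m_1$ with $\max|f_i|\geq\exp(-L^C)$. Then $\sum h_if_i=1$ for
some moderate holomorphic functions $h_i$ on $\Delta^m_{1/2}$.
\item[(ii)] Finitely many $f_i\in\E$ with
$\max|f_i(z)|\geq\exp(-(2+|z|)^k)$ generate the unit ideal of $\E$.
\end{itemize}
\end{lemma}

\section{Circles}\label{se:circles}

The first lemma finds a circle on which a given function is not too
small. The second one reaches the unit circle from its center by
polynomially many moves, each of which is nearly local.

\begin{lemma}\label{lem:circle}
Let $\delta$ be holomorphic on the unit ball of $\C^n$, with
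$\delta(0)=1$ and $|\delta|\leq e^L$. There is a vector $v$ with
$1/8\leq|v|\leq1/4$ such that $1/\delta$ is moderate within distance
$c/L$ of the circle $\TT v$.
\end{lemma}

\begin{proof}
By Jensen's formula, the zero set $Z$ of $\delta$ has
$(2n-2)$-dimensional volume at most $CL$ in the ball of radius $1/2$. By
Lelong's inequality, a ball of small radius $\eta$ centered on $Z$
contains a volume at least $c\eta^{2n-2}$ of $Z$. Hence
$Z\cap\{|z|\leq1/3\}$ is covered by $CL\eta^{2-2n}$ balls of radius
$2\eta$. Rotating these balls, we see that
\[
\{v\colon |v|\leq1/4,\ \dist(\TT v,Z)<2\eta\}
\]
has volume at most $CL\eta$. For $\eta=c/L$ with $c$ small, we can thus
choose $v$ outside this set with $1/8\leq|v|\leq1/4$.

The function $\zeta\mapsto\delta(\zeta v)$ has at most $CL$ zeros in
$|\zeta|\leq3$, all at distance at least $\eta$ from $\TT$. Dividing by
their Blaschke product and applying Harnack's inequality, we get
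$|\delta|\geq(c\eta)^{CL}$ on $\TT v$. To conclude, apply Harnack's
inequality to $L-\log|\delta|$ on the balls of radius $2\eta$ centered
on $\TT v$.
\end{proof}

When using this lemma we write points of $\C^n$ as $u+\zeta v$, with
$u\in v^\perp$, and take $(u,\zeta)$ as coordinates.

\begin{lemma}\label{lem:chain}
There are an integer $J\leq CL^2$ and points $c_1,\dots,c_J\in\DD$ with
the following property. For any $M\geq L$ there are Laurent polynomials
\[
\gamma_0=0,\ \gamma_1,\ \dots,\ \gamma_J=\zeta
\]
of size at most $M^C$, mapping $\TT$ into $\DD$, such that for any $j$
and any $\zeta\in\TT$ one of the following holds:
\begin{itemize}
\item[(a)] both $\gamma_{j-1}(\zeta)$ and $\gamma_j(\zeta)$ are within
distance $1/L$ of $c_j$;
\item[(b)] $|\gamma_j(\zeta)-\gamma_{j-1}(\zeta)|\leq e^{-M}$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $\TT$ into $\ell=\lceil 6L\rceil$ equal arcs $I_a$ with centers
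$\omega_a$. Let $\chi_a$ be the convolution of the characteristic
function of $I_a$ with the probability density proportional to
$(1+\cos t)^m$. The $\chi_a$ are Laurent polynomials of degree at most
$m$, nonnegative on $\TT$, with sum $1$. At angular distance more than
$1/\ell$ from $I_a$ one has $\chi_a\leq C\sqrt m\,e^{-cm/\ell^2}$. This
is at most $e^{-M}$ for a suitable $m\leq M^C$.

Set $J=\ell^2$. For $j=(k-1)\ell+a$ with $1\leq k,a\leq\ell$, set
\[
\gamma_j=\frac{k-1+\chi_1+\dots+\chi_a}{\ell}\,\zeta,\qquad
c_j=\frac k\ell\,\omega_a.
\]
If $\zeta$ is within angular distance $1/\ell$ of $I_a$, then
$\gamma_{j-1}(\zeta)$ and $\gamma_j(\zeta)$ are within $(\pi+2)/\ell$ of
$c_j$, and (a) holds. Otherwise (b) holds.
\end{proof}

It will be essential that $J$ does not depend on $M$.

\section{Birkhoff factorization}\label{se:birk}

In this section we remove the negative powers from a Laurent polynomial
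approximation. The point is that the result is again polynomial in the
parameters.

\begin{proposition}\label{pro:birk}
There is a constant $C$ with the following property. Let $K\subset\C^m$
be nonempty, and let $g\colon K\times\DD\to\SL_r$ be holomorphic in the
second variable, with $\|g\|\leq e^L$. Let
$G\in\SL_r(\C[u,\zeta,\zeta^{-1}])$ have size at most $D$, where
$D\geq2$. Assume
\[
\|G-g\|\leq\varepsilon\text{ on }K\times\TT,\qquad
D^Ce^{CL}\varepsilon\leq1.
\]
Then there is $H\in\SL_r(\C[u,\zeta])$ of size at most $D^C$ such that
\[
\|H(u,\zeta)-g(u,\zeta)g(u,0)^{-1}\|\leq D^Ce^{CL}\varepsilon
\quad\text{for }u\in K,\ |\zeta|\leq1/2.
\]
\end{proposition}

\begin{proof}
Set $d=\lceil rD\rceil$, so that the powers of $\zeta$ in $G$ and in
$G^{-1}=\adj G$ lie in $[-d,d]$. Let $\mathcal X$ be the space of
$r\times r$ Laurent polynomials in $\zeta$ with powers in $[-2d,-1]$,
endowed with the $L^2(\TT)$ norm. Let $\Pi$ be the orthogonal projection
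onto $\mathcal X$. Consider
\[
T_G\colon\mathcal X\to\mathcal X,\quad X\mapsto\Pi(XG),
\qquad q(u)=\det T_G.
\]
Then $q$ is a polynomial of size at most $D^C$.

\medskip\noindent(i)
Fix $u\in K$ and define $T_g$ in the same way. As $g$ is holomorphic in
$\zeta$, the operator $T_g$ is block triangular, and its diagonal blocks
are the right multiplication by $g(u,0)$. Hence $\det T_g=1$. Its
inverse is $T_{g^{-1}}$, which has norm at most $e^{CL}$. Since
$\|T_G-T_g\|\leq\varepsilon$, we get
\begin{equation}\label{eq:q}
|q(u)-1|\leq D^Ce^{CL}\varepsilon,\qquad\|T_G^{-1}\|\leq e^{CL}.
\end{equation}
In particular, $q$ is not the zero polynomial.

\medskip\noindent(ii)
For any $u\in\C^m$ with $q(u)\neq0$, set $X=-T_G^{-1}\Pi(G)$. Then
\[
(1+X)G=P+R,
\]
where $P$ is a polynomial in $\zeta$ and $R$ has only powers smaller
than $-2d$. We claim that $R=0$. In the identity $1+X=PG^{-1}+RG^{-1}$,
the first summand has powers at least $-d$ and the second one has powers
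smaller than $-d$. Hence $RG^{-1}\in\mathcal X$. Since
$T_G(RG^{-1})=\Pi(R)=0$, the claim follows.

Thus $\det P=\det(1+X)$ is a polynomial both in $\zeta$ and in
$\zeta^{-1}$, and it equals $1$ at infinity. So $\det P=1$. By Cramer's
rule, $\widetilde P=qP$ is a polynomial in $(u,\zeta)$ of size at most
$D^C$. Set
\begin{align*}
H(u,\zeta)&=P(u,q^r\zeta)\,P(u,0)^{-1}\\
&=1+\frac{\widetilde P(u,q^r\zeta)-\widetilde P(u,0)}{q^r}\,
\adj\widetilde P(u,0).
\end{align*}
The first expression shows that $\det H=1$. The second one shows that
$H$ is a polynomial of size at most $D^C$.

\medskip\noindent(iii)
Let again $u\in K$. Since $\Pi(G)=\Pi(G-g)$, it follows from
\eqref{eq:q} that $\|X\|\leq D^Ce^{CL}\varepsilon$ on $\TT$. Hence
$\|P-g\|\leq D^Ce^{CL}\varepsilon$ on $\TT$, and on $\DD$ by the maximum
principle. For $|\zeta|\leq1/2$, by \eqref{eq:q} and Cauchy's inequality
one has $|q^r\zeta|\leq3/4$ and
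\[
\|g(u,q^r\zeta)-g(u,\zeta)\|\leq D^Ce^{CL}\varepsilon.
\]
As $P(u,0)^{-1}=\adj P(u,0)$, the statement follows.
\end{proof}

\section{Polynomial approximation}\label{se:approx}

We first approximate on a ball whose radius is a negative power of $L$,
and then on a fixed polydisc.

\medskip

Note that, given constants $C$ and $C'$, one has
\begin{equation}\label{eq:M}
M^Ce^{CL-M}\leq e^{-C'L}\quad\text{for }M=C_1L,
\end{equation}
provided that the constant $C_1$ is large enough.

\begin{lemma}\label{lem:locapprox}
Let $g$ be a holomorphic map from the unit ball of $\C^n$ to $\SL_r$,
with $\|g\|\leq e^L$. There is a moderate $G\in\SL_r(\C[z])$ such that
$\|G-g\|\leq e^{-L}$ for $|z|\leq L^{-C}$.
\end{lemma}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being clear. Replacing $L$
by a multiple, we may assume $g(0)=1$.

Let $\delta$ be the product of the leading principal minors of $g$. By
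Gaussian elimination, $g$ is a product of a fixed number of elementary
matrices whose entries are universal polynomials in $1/\delta$ and the
entries of $g$. (For the diagonal factor, recall that
$\operatorname{diag}(t,t^{-1})$ is a product of elementary matrices over
$\mathbb Z[t,t^{-1}]$.) Apply Lemma~\ref{lem:circle} to $\delta$. In the
coordinates $(u,\zeta)$, the entries of the elementary factors are
holomorphic and moderate for $|u|\leq c/L$ and
$\bigl||\zeta|-1\bigr|\leq c/L$.

Let $M\geq L$ and $K=\{|u|\leq c'/L\}$, with $c'$ small. Truncating the
Laurent series of these entries, we obtain a matrix in
$\SL_r(\C[u,\zeta,\zeta^{-1}])$ of size at most $M^C$ which is within
$e^{-M}$ of $g$ on $K\times\TT$. By Proposition~\ref{pro:birk} and
\eqref{eq:M}, there is a moderate $H\in\SL_r(\C[u,\zeta])$ within
$e^{-C'L}$ of $g(u,\zeta)g(u,0)^{-1}$ for $u\in K$ and
$|\zeta|\leq1/2$. By the induction hypothesis, applied with $C'L$ in
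place of $L$, there is a moderate $H'\in\SL_r(\C[u])$ within $e^{-C'L}$
of $g(u,0)$ for $|u|\leq L^{-C}$. For $C'$ large, $G=HH'$ has the
required properties.
\end{proof}

\begin{theorem}\label{thm:approx}
Let $g\colon\Delta^n_1\to\SL_r$ be holomorphic, with $\|g\|\leq e^L$.
There is $G\in\SL_r(\C[z])$ of size at most $L^C$ such that
$\|G-g\|\leq e^{-L}$ on $\Delta^n_{1/4}$. The constant $C$ depends only
on $n$ and $r$.
\end{theorem}

\begin{proof}
We show by induction on $k$ that the statement holds with
$\Delta^n_{1/4}$ replaced by
$\Delta^k_{1/4}\times\Delta^{n-k}_{\eta}$, where $\eta=L^{-C}$. The case
$k=0$ is Lemma~\ref{lem:locapprox}.

Assume the case $k$. Set $\zeta=2z_{k+1}$ and denote by $u$ the other
coordinates, so that $g$ is defined for $|\zeta|\leq2$. Let $M\geq L$.
For $a\in\DD$, apply the induction hypothesis to $g(u,a+\zeta)$, with
$M$ in place of $L$. We get a number $D=M^C\geq M$ and matrices
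$G_a\in\SL_r(\C[u,\zeta])$ of size at most $D$ such that
\begin{equation}\label{eq:Ga}
\|G_a-g\|\leq e^{-M}\quad\text{on }K\times\{|\zeta-a|\leq1/D\},
\end{equation}
where $K=\Delta^k_{1/4}\times\Delta^{n-k-1}_{1/D}$.

Apply Lemma~\ref{lem:chain} with $D$ in place of $L$, and with a large
constant multiple $M'$ of $D$ in place of $M$. Set
\[
\Gamma_j=G_{c_j}(u,\gamma_j)\,G_{c_j}(u,\gamma_{j-1})^{-1},\qquad
g_j=g(u,\gamma_j).
\]
We claim that
\begin{equation}\label{eq:Gamma}
\|g_j^{-1}\Gamma_j\,g_{j-1}-1\|\leq e^{CL-M}\quad\text{on }K\times\TT.
\end{equation}
In case (a) this follows from \eqref{eq:Ga}. In case (b) it follows from
the bounds $\|\Gamma_j-1\|\leq e^{CD-M'}\leq e^{-M}$ and
$\|g_j-g_{j-1}\|\leq e^{L-M'}$.

The matrix
\[
\Gamma=\Gamma_J\cdots\Gamma_1\,G_0(u,0)\in\SL_r(\C[u,\zeta,\zeta^{-1}])
\]
has size at most $M^C$. Since $g_J=g$, on $K\times\TT$ one has
\[
g^{-1}\Gamma=(g_J^{-1}\Gamma_J\,g_{J-1})\cdots(g_1^{-1}\Gamma_1\,g_0)\,
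(g_0^{-1}G_0(u,0)).
\]
There are at most $M^C$ factors. Choose $M$ as in \eqref{eq:M}. Then
\eqref{eq:Ga} and \eqref{eq:Gamma} give
$\|\Gamma-g\|\leq M^Ce^{CL-M}$ on $K\times\TT$.

Let $H$ be obtained from $\Gamma$ by Proposition~\ref{pro:birk}. Then
$G=H\,G_0(u,0)$ has size at most $M^C$, and it is within $M^Ce^{CL-M}$
of $g$ for $u\in K$ and $|z_{k+1}|\leq1/4$. None of these constants $C$
depends on $C_1$, so the case $k+1$ follows from \eqref{eq:M}.
\end{proof}

\section{Horrocks' theorem with bounds}\label{se:horr}

We now turn to vector bundles, given as images of idempotent matrices.
We show that a bundle which is trivial along a circle does not vary
inside it.

\begin{proposition}\label{pro:horr}
Let $p$, $a$, $b$ be holomorphic matrices on
$\Delta^m_1\times\{|\zeta|\leq2\}$, of dimensions $N\times N$,
$r\times N$, $N\times r$, and of norm at most $e^L$. Assume that $p$ is
an idempotent of rank $r$ and that
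\[
|\det(apb)|\geq e^{-L}\quad\text{on }\Delta^m_1\times\TT.
\]
Then $p(u,\zeta)\sim p(u,0)$ on $\Delta^m_{1/2}\times\DD$.
\end{proposition}

By rescaling, the same holds when $u$ ranges in any polydisc.

\begin{proof}
Here ``polynomial'' means polynomial in $\zeta$ with coefficients
holomorphic on $\Delta^m_1$. Congruences are taken among holomorphic
functions on $\Delta^m_1\times\DD$. By the maximum principle, such a
function is moderate as soon as it is moderate on $\Delta^m_1\times\TT$.

\medskip\noindent(i) \emph{Normalization.}
Set $\delta=\det(apb)$. The number $d$ of zeros of $\delta(u,\cdot)$ in
$\DD$ is constant, and $d\leq CL$ by Jensen's formula. Let $w$ be the
monic polynomial with these zeros. It is moderate. Since $|w|\geq1$ for
$|\zeta|=2$, the function $\delta/w$ is moderate, and hence $1/w$ is
moderate on $\Delta^m_1\times\TT$.

The map $\Lambda^ra\colon\Lambda^r\im p\to\C$ is a section of a line
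bundle, and its divisor is contained in that of $\delta$. On
$\Delta^m_1\times\DD$ we can thus write
\[
\Lambda^ra=w_1\theta,
\]
where $w_1$ is a monic polynomial dividing $w$, and $\theta$ is a
nowhere vanishing linear form on $\Lambda^r\im p$.

Replace $a$ by $ap$ and $b$ by $pb\,\adj(apb)\,w/\delta$. The new
matrices are holomorphic and moderate on $\Delta^m_1\times\DD$, and
\begin{equation}\label{eq:ab}
ab=w\,1_r,\qquad ba=wp.
\end{equation}
The second identity holds because $b$ is an isomorphism onto $\im p$
where $w\neq0$. If $d=0$ we are done, so let $d\geq1$. The section
$w_1w^{-r}\Lambda^rb$ is dual to $\theta$. It is therefore holomorphic,
and so it is moderate. Hence
\begin{equation}\label{eq:theta}
\|\theta\|\geq\exp(-L^C).
\end{equation}

\medskip\noindent(ii) \emph{A polynomial model.}
Let $a_1$, $b_1$ be the remainders of $a$, $b$ modulo $w^2$. They are
polynomials of degree less than $2d$. They are moderate by the formula
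\[
a_1(u,\zeta)=\frac1{2\pi i}\int_\TT\frac{a(u,t)}{w(u,t)^2}\,
\frac{w(u,t)^2-w(u,\zeta)^2}{t-\zeta}\,dt.
\]
By \eqref{eq:ab}, $a_1b_1=w+w^2S$ for a moderate polynomial matrix $S$,
and $b_1a_1\equiv0$ modulo $w$. Set
\[
\alpha=\begin{pmatrix}a_1&w\,1_r\end{pmatrix},\qquad
\beta=\begin{pmatrix}b_1\\-wS\end{pmatrix}.
\]
Then $\alpha\beta=w$, and $\beta\alpha$, $b\alpha$, $\beta a$ are
divisible by $w$. So $P=\beta\alpha/w$ is a moderate polynomial
idempotent. The matrices $U=b\alpha/w$ and $U'=\beta a/w$ are
holomorphic and moderate, and
\[
UU'=p,\qquad U'U=P,\qquad pU=U,\qquad aU=\alpha.
\]
Thus $p\sim P$, and it is enough to prove $P(u,\zeta)\sim P(u,0)$.

\medskip\noindent(iii) \emph{Frames with denominator independent of
$\zeta$.}
Let $Y$ range over the $(N+r)\times(r+1)$ matrices with entries in
$\DD$. Choose $\kappa=\exp(-L^C)$ such that
$\|\kappa\alpha Y\|\leq|w|^2/2$ on $\Delta^m_1\times\TT$. As
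$\deg\alpha<2d$, this inequality persists for $|\zeta|\geq1$. Let
$e_1,\dots,e_{r+1}$ be the columns of
$(w^21_r\ \ 0)+\kappa\alpha Y$. Then $e_i=av_i$, where
$v_i\in\im p$ are the columns of
\begin{equation}\label{eq:v}
(wb\ \ 0)+\kappa UY.
\end{equation}
It follows that all the $r\times r$ minors formed from the $e_i$ and the
columns of $\alpha$ are divisible by $w_1$. Consider the moderate
polynomials
\[
f=\frac{\det(e_1,\dots,e_{r-1},e_r)}{w_1},\qquad
h=\frac{\det(e_1,\dots,e_{r-1},e_{r+1})}{w_1}.
\]
The polynomial $f$ is monic, and by the choice of $\kappa$ its roots lie
in $\DD$. Let $\rho(u,Y)$ be the determinant of the multiplication by
$h$ modulo $f$, that is, the product of the values of $h$ at the roots
of $f$. It is a moderate polynomial in $Y$. By Cramer's rule,
$\rho=xf+yh$ for some moderate polynomials $x$, $y$.

The matrix $e=(e_1,\dots,e_{r-1},xe_r+ye_{r+1})$ has determinant
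$\rho w_1$. Hence $A=\beta e/w$ and $B=\adj(e)\,\alpha/w_1$ are moderate
polynomial matrices with
\begin{equation}\label{eq:AB}
AB=\rho P,\qquad BA=\rho\,1_r.
\end{equation}

\medskip\noindent(iv) \emph{A lower bound.}
Let us show that for each $u$ there is a $Y$ with
$|\rho(u,Y)|\geq\exp(-L^C)$.

Fix $u$ and $\zeta\in\DD$, and choose $Y$ at random with the uniform
law. By \eqref{eq:v}, the $v_i$ are independent random vectors in the
$r$-dimensional space $\im p$. The map $\kappa U$ onto this space has
the moderate right inverse $\kappa^{-1}U'$. Hence, for a subspace
$W\subset\im p$ of codimension at least $k$,
\[
\operatorname{Prob}\{\dist(v_i,W)\leq t\}\leq\exp(L^C)\,t^{2k}.
\]
For $i<r$ let $d_i$ be the distance from $v_i$ to the span of
$v_1,\dots,v_{i-1}$. Let $d_r$ be the larger of the distances from $v_r$
and $v_{r+1}$ to the span of $v_1,\dots,v_{r-1}$. For each $i\leq r$,
conditionally on $v_1,\dots,v_{i-1}$, the probability that $d_i\leq t$
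is at most $\exp(L^C)\,t^4$. So the conditional expectation of
$d_i^{-3}$ is moderate. Since
\[
\varphi:=\max(|f|,|h|)=\|\theta\|\,d_1\cdots d_r,
\]
it follows from \eqref{eq:theta} that the expectation of $\varphi^{-3}$
is moderate.

By Fubini's theorem, there is a $Y$ for which $\int_\DD\varphi^{-3}$ is
moderate. Suppose that $\varphi\leq\varepsilon\leq1$ at some point of
$\DD$. As $\varphi$ has a moderate Lipschitz constant, one has
$\varphi\leq2\varepsilon$ on a subset of $\DD$ of area at least
$\exp(-L^C)\,\varepsilon^2$. Therefore $1/\varepsilon$ is moderate. In
particular, $|h|\geq\exp(-L^C)$ at each root of $f$. There are at most
$2rd$ roots, so the bound on $\rho$ follows.

\medskip\noindent(v) \emph{Patching.}
Choose $\ell\leq L^C$ larger than the degree of $\rho$ in $Y$. Let
$Y_1,\dots,Y_K$ be the matrices whose entries are $\ell$-th roots of
unity. Their number is polynomially bounded. Denote by $\rho_k$, $A_k$,
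$B_k$ the corresponding objects. By discrete Fourier inversion, the
coefficients of $\rho(u,\cdot)$ are bounded by $\max_k|\rho_k(u)|$. By
(iv), this maximum is then at least $\exp(-L^C)$.
Lemma~\ref{lem:corona}~(i) gives moderate holomorphic functions $t_k$ on
$\Delta^m_{1/2}$ with $\sum t_k\rho_k=1$. We discard the indices for
which $\rho_k$ vanishes identically.

Set $\zeta_k=(t_1\rho_1+\dots+t_k\rho_k)\zeta$, so that $\zeta_0=0$ and
$\zeta_K=\zeta$. Omitting $u$ from the notation, set
\[
V_k=\frac{A_k(\zeta_k)B_k(\zeta_{k-1})}{\rho_k},\qquad
V'_k=\frac{A_k(\zeta_{k-1})B_k(\zeta_k)}{\rho_k}.
\]
By \eqref{eq:AB}, one has $V_kV'_k=P(\zeta_k)$,
$V'_kV_k=P(\zeta_{k-1})$, and
\[
V_k=P(\zeta_{k-1})+t_k\zeta\,
\frac{A_k(\zeta_k)-A_k(\zeta_{k-1})}{\zeta_k-\zeta_{k-1}}\,
B_k(\zeta_{k-1}).
\]
The divided difference is a moderate polynomial evaluated at moderate
arguments. So $V_k$ is holomorphic and moderate on
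$\Delta^m_{1/2}\times\DD$, and likewise $V'_k$. Hence
$P(\zeta)\sim P(\zeta_{K-1})\sim\dots\sim P(0)$.
\end{proof}

\section{Triviality: polydiscs}\label{se:poly}

The argument runs parallel to that of Section~\ref{se:approx}, with
Proposition~\ref{pro:horr} in the role of Proposition~\ref{pro:birk}.

\begin{lemma}\label{lem:loctriv}
Let $p$ be a holomorphic idempotent on the unit ball of $\C^n$, with
$\|p\|\leq e^L$. Then $p$ is moderately trivial for $|z|\leq L^{-C}$.
\end{lemma}

\begin{proof}
Let $b$ be an isometry of $\C^r$ onto $\im p(0)$, and set $a=b^*p(0)$.
Then $ab=1$ and $ba=p(0)$, which settles the case $n=0$. For $n\geq1$,
apply Lemma~\ref{lem:circle} to $\delta=\det(apb)$. In the resulting
coordinates, Proposition~\ref{pro:horr} gives $p(u,\zeta)\sim p(u,0)$
for $|u|\leq c/L$ and $\zeta\in\DD$. We conclude by induction on $n$.
\end{proof}

\begin{theorem}\label{thm:triv}
Let $p$ be a holomorphic $N\times N$ idempotent on $\Delta^n_1$, with
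$\|p\|\leq e^L$. There are holomorphic matrices $A$, $B$ on $\Delta^n_c$
such that
\[
AB=p,\qquad BA=1,\qquad\|A\|,\|B\|\leq\exp(L^C).
\]
The constants $c$ and $C$ depend only on $n$ and $N$.
\end{theorem}

\begin{proof}
We show by induction on $k$ that $p$ is moderately trivial on
$\Delta^k_c\times\Delta^{n-k}_\eta$, where $\eta=L^{-C}$. The case $k=0$
is Lemma~\ref{lem:loctriv}.

Assume the case $k$. Set $\zeta=2z_{k+1}$ and denote by $u$ the other
coordinates. Apply the induction hypothesis to $p(u,s+\zeta)$ for each
$s\in\DD$, and replace $L$ by a power of $L$. We obtain holomorphic
matrices $A_s$, $B_s$ of norm at most $e^L$ with
\[
A_sB_s=p,\quad B_sA_s=1\quad\text{on }K\times\{|\zeta-s|\leq2/L\},
\]
where $K=\Delta^k_c\times\Delta^{n-k-1}_{1/L}$.

Let $J$ and $c_j$ be as in Lemma~\ref{lem:chain}, and let $M\geq L$.
Truncate the Taylor series of $A_{c_j}$ and $B_{c_j}$ at $\zeta=c_j$.
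This gives polynomials $\widetilde A_j$, $\widetilde B_j$ in $\zeta$, of
size at most $M^C$, which approximate them within $e^{-M}$ for $u\in K$
and $|\zeta-c_j|\leq1/L$. Choose the $\gamma_j$ with a large fixed power
of $M$ in place of $M$. Omitting $u$ from the notation, set
$p_j=p(\gamma_j)$ and
\begin{align*}
T_j&=1+\bigl(\widetilde A_j(\gamma_j)-\widetilde A_j(\gamma_{j-1})\bigr)
\widetilde B_j(\gamma_{j-1}),\\
T'_j&=1+\bigl(\widetilde A_j(\gamma_{j-1})-\widetilde A_j(\gamma_j)\bigr)
\widetilde B_j(\gamma_j).
\end{align*}
Write $\approx$ for equality on $K\times\TT$ up to an error
$e^{CL-M}$. In case (a),
\[
T_jp_{j-1}\approx A_{c_j}(\gamma_j)B_{c_j}(\gamma_{j-1}),\qquad
T'_jp_j\approx A_{c_j}(\gamma_{j-1})B_{c_j}(\gamma_j).
\]
In case (b), $T_j\approx1$, $T'_j\approx1$ and $p_j\approx p_{j-1}$. So,
in both cases, $T_j$ and $T'_j$ have norm at most $e^{CL}$ and
\begin{equation}\label{eq:T}
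T_jp_{j-1}\approx p_jT_jp_{j-1},\qquad
T'_jp_jT_jp_{j-1}\approx p_{j-1}.
\end{equation}

Set
\[
b=T_J\cdots T_1\,A_0(u,0),\qquad a=B_0(u,0)\,T'_1\cdots T'_J.
\]
Note that $p_J=p$ and $A_0(u,0)=p_0A_0(u,0)$. By the first relation in
\eqref{eq:T}, we may insert $p_j$ on the left of each $T_j$ in the
product $apb$. By the second one, the product then collapses to
$B_0(u,0)p_0A_0(u,0)=1$. Adding up the errors, we get
\[
\|apb-1\|\leq e^{CLJ-M}\quad\text{on }K\times\TT.
\]
Since $J\leq CL^2$ does not depend on $M$, this is at most $1/2$ for a
polynomially bounded $M$.

Now $a$ and $b$ are moderate Laurent polynomials in $\zeta$. Multiplying
them by a power of $\zeta$, we make them moderate polynomials with
$|\det(apb)|\geq2^{-r}$ on $K\times\TT$. By
Proposition~\ref{pro:horr}, $p(u,\zeta)\sim p(u,0)\sim1_r$ on
$\frac12K\times\DD$. This is the case $k+1$.
\end{proof}

\section{Triviality: affine space}\label{se:affine}

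Theorem~\ref{thm:triv} provides a frame on each large polydisc. We use
Theorem~\ref{thm:approx} to make these frames converge.

\begin{theorem}\label{thm:main}
Let $p$ be an idempotent matrix of rank $r$ with entries in $\E$. There
are matrices $A$, $B$ with entries in $\E$ such that $AB=p$ and
$BA=1_r$. In other words, finitely generated projective $\E$-modules are
free.
\end{theorem}

\begin{proof}
We may assume $r\geq1$. Write $\Delta_R=\Delta^n_R$. By
Theorem~\ref{thm:triv} and rescaling, there is $\mu\geq1$ with the
following property. For each $R\geq2$ there are holomorphic matrices
$A_R$, $B_R$ on $\Delta_{4R}$ with
\begin{equation}\label{eq:AR}
A_RB_R=p,\qquad B_RA_R=1,\qquad\|A_R\|,\|B_R\|\leq\exp(R^\mu).
\end{equation}

\medskip\noindent(i)
We first trivialize the determinant. For $j\geq1$ set
$s_j=\Lambda^rA_{2^j}$. On $\Delta_{2^{j+2}}$ one has
$s_{j+1}=e^{\varphi_j}s_j$, where $\varphi_j$ is holomorphic,
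$|\operatorname{Re}\varphi_j|=O(2^{\mu j})$ and
$|\operatorname{Im}\varphi_j(0)|\leq\pi$. By the Borel-Carath\'eodory
inequality, $|\varphi_j|=O(2^{\mu j})$ on $\Delta_{2^{j+1}}$.

Fix an integer $m>\mu$, and let $\tau_j$ be the Taylor polynomial of
$\varphi_j$ of degree $m-1$. On $\Delta_{2^k}$, the functions
$\varphi_j-\tau_j$ for $j\geq k$ and the functions $\tau_j$ for $j<k$
are $O(2^{\mu j+m(k-j)})$. Hence
\[
s=s_k\exp\Bigl(\sum_{j\geq k}(\varphi_j-\tau_j)-\sum_{j<k}\tau_j\Bigr)
\]
is well defined on $\Delta_{2^k}$ and does not depend on $k$. The
argument of the exponential is $O(2^{mk})$. Thus $s$ is a nowhere
vanishing section of $\Lambda^r\im p$, and both $\|s\|$ and
$\|s\|^{-1}$ are of finite order.

Multiply the first column of $A_R$ by a unit, and divide the first row
of $B_R$ by the same unit, so that $\Lambda^rA_R=s$. After increasing
$\mu$, \eqref{eq:AR} still holds.

\medskip\noindent(ii)
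Let $\nu\geq1$ be a number to be chosen below, and set
\[
R_0=2,\qquad R_{k+1}=R_k^{\nu+1},\qquad g_k=B_{R_k}A_{R_{k+1}}.
\]
Then $g_k$ maps $\Delta_{4R_k}$ to $\SL_r$, one has
$A_{R_{k+1}}=A_{R_k}g_k$, and $\|g_k^{\pm1}\|\leq\exp(2R_{k+1}^\mu)$.
We construct $H_k\in\SL_r(\C[z])$, of size at most $R_k^\nu$, such that
\begin{equation}\label{eq:hk}
h_k=H_k^{-1}g_kH_{k+1}\quad\text{satisfies}\quad
\|h_k-1\|\leq2^{-k-1}\text{ on }\Delta_{R_k}.
\end{equation}
The constants $C$, $C_0$, $C_1$ below depend only on $n$ and $r$.

Start with $H_0=1$. Given $H_k$, the bound on its size implies
\begin{equation}\label{eq:Hk}
\|H_k^{\pm1}\|\leq\exp(CR_k^\nu\log R_k)\leq\exp(CR_{k+1})
\quad\text{on }\Delta_{R_k}.
\end{equation}
Apply Theorem~\ref{thm:approx} to $z\mapsto g_k(4R_kz)^{-1}$ with
$L=C_1R_{k+1}^\mu$, and scale back. We get $G_k\in\SL_r(\C[z])$, of size
at most $L^{C_0}$, within $e^{-L}$ of $g_k^{-1}$ on $\Delta_{R_k}$. Set
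$H_{k+1}=G_kH_k$. By \eqref{eq:Hk}, the estimate \eqref{eq:hk} holds if
$C_1$ is large. The size of $H_{k+1}$ is at most
\[
(C_1R_{k+1}^\mu)^{C_0}+R_{k+1}.
\]
As $R_{k+1}\geq2$, this is at most $R_{k+1}^\nu$ if $\nu$ was chosen
large in terms of $\mu$, $C_0$ and $C_1$.

\medskip\noindent(iii)
By \eqref{eq:hk}, the product $Q_k=h_kh_{k+1}\cdots$ converges uniformly
on $\Delta_{R_k}$, and $Q_k^{\pm1}$ is bounded independently of $k$. The
matrices
\[
A=A_{R_k}H_kQ_k,\qquad B=Q_k^{-1}H_k^{-1}B_{R_k}
\]
do not depend on $k$. They are thus entire, and $AB=p$, $BA=1$. By
\eqref{eq:AR} and \eqref{eq:Hk}, their norms on $\Delta_{R_k}$ are at
most $\exp(CR_{k+1}^\mu)$. For $z\notin\Delta_{R_{k-1}}$ one has
$R_{k+1}\leq|z|^{(\nu+1)^2}$. So $A$ and $B$ are of finite order.
\end{proof}

\begin{remark}\label{rem:type}
The theorem fails for entire functions of exponential type, already for
$n=r=1$. The function $f=-\sin(2\pi z)\,\Gamma'(z)/(2\pi\Gamma(z))$ is
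entire of exponential type. It equals $0$ at the positive integers and
$1$ at the other integers. The product of the ideals $(\sin\pi z,f)$ and
$(\sin\pi z,1-f)$ is $(\sin\pi z)$, so the first of them is projective.
A generator would have exactly the positive integers as its zeros, which
Lindel\"of's theorem forbids.
\end{remark}

\section{Applications}\label{se:appl}

We deduce here the statements (i), (ii), (iii) of the introduction,
beginning with (ii).

\begin{corollary}\label{cor:smith}
Let $F$ be a matrix over $\E$ of constant rank $r$, and assume that
$\|\Lambda^rF(z)\|\geq\exp(-(2+|z|)^k)$ for some $k$. There are
matrices $U$, $V$, invertible over $\E$, with
\[
F=U\begin{pmatrix}1_r&0\\0&0\end{pmatrix}V.
\]
In particular, a row of length $m\geq2$ satisfying this condition with
$r=1$ is the first row of a matrix in $\SL_m(\E)$.
\end{corollary}

\begin{proof}
For $I$ a set of $r$ rows and $J$ a set of $r$ columns, one has
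\[
F_{\bullet J}\adj(F_{IJ})F_{I\bullet}=\det(F_{IJ})\,F.
\]
By Lemma~\ref{lem:corona}~(ii), the minors $\det F_{IJ}$ generate the
unit ideal. Hence there is a matrix $F^+$ over $\E$ with $FF^+F=F$. So
the kernel, the image and the cokernel of $F$ are finitely generated
projective modules, and they are free by Theorem~\ref{thm:main}. For the
last statement, rescale the last row to make the determinant equal to
one.
\end{proof}

Let us now consider bundles of finite order in the metric sense
of~\cite{CG75}. We use the Ohsawa-Takegoshi theorem in the following
form (see~\cite{Ohs88,Dem00}). If $E$ is a Nakano semipositive bundle on
$\VV$ and $v\in E_z$, there is a holomorphic section $s$ with $s(z)=v$
and
\[
\int_\VV|s(w)|^2(1+|w-z|^2)^{-n-1}\leq C|v|^2.
\]

\begin{corollary}\label{cor:metric}
Let $E$ be a Hermitian holomorphic vector bundle of rank $r$ on $\VV$,
whose curvature has norm $O((1+|z|)^k)$ for some $k$. There is an
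isomorphism $\Phi\colon\VV\times\C^r\to E$ such that $\|\Phi\|$ and
$\|\Phi^{-1}\|$ are of finite order.
\end{corollary}

\begin{proof}
Choose $\psi=m(1+|z|^2)^m$ with $m$ so large that the metric of $E$
becomes Nakano positive when multiplied by $e^{-\psi}$, and Griffiths
negative when multiplied by $e^\psi$. Let $\mathcal H$ be the Hilbert
space of holomorphic sections with
\[
\int_\VV|s|^2e^{-\psi}(1+|z|^2)^{-n-1}<\infty.
\]
Since $|s|^2e^\psi$ is plurisubharmonic, the norm of the evaluation map
$\mathcal H\to E_z$ is of finite order in $z$. By the Ohsawa-Takegoshi
theorem, this map has a right inverse whose norm is of finite order.

Consider the random holomorphic section $\sum\xi_i\sigma_i$, where
$(\sigma_i)$ is an orthonormal basis of $\mathcal H$ and the $\xi_i$ are
independent standard complex Gaussian variables. By the above, its
covariance at $z$ and the inverse of its covariance are of finite order.
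Take $N$ independent copies of this section, and independently do the
same for $E^*$. We get random bundle maps
\[
s\colon\VV\times\C^N\to E,\qquad t\colon E\to\VV\times\C^N,
\qquad F=ts.
\]
For $N$ large, the least singular value of a standard Gaussian
$r\times N$ matrix has a finite moment of order $-r(2n+1)$. Hence the
expectation of
\[
\chi=\|s\|^2+\|t\|^2+\|\Lambda^rF\|^{-2n-1}
\]
is of finite order. We can thus choose $s$ and $t$ such that
$\chi\exp(-|z|^{m'})$ is integrable for some $m'$.

By the mean value inequality, $s$, $t$ and $F$ are then of finite order.
If $\|\Lambda^rF(z)\|\leq\varepsilon\leq1$, then
$\|\Lambda^rF\|\leq2\varepsilon$ on a ball around $z$ of radius
$\varepsilon\exp(-(2+|z|)^{m''})$, for a fixed $m''$. Integrating $\chi$
over this ball, we find that $1/\varepsilon$ is bounded by a function of
finite order. So $F$ satisfies the hypothesis of
Corollary~\ref{cor:smith}. Let $A$ consist of the first $r$ columns of
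$V^{-1}$, and $B$ of the first $r$ rows of $U^{-1}$. Then
$(Bt)(sA)=1_r$, and we take $\Phi=sA$.
\end{proof}

Without growth conditions, the next statement goes back to
Forster-Ramspott~\cite{FR66}. It applies to all smooth curves in $\C^3$,
a case which, as we recall, was treated by Cornalba and Griffiths. The
reduction to a bundle of rank two is Serre's.

\begin{corollary}\label{cor:ci}
Let $Z\subset\VV$ be a smooth algebraic subvariety of pure codimension
two, with ideal $I\subset\C[z]$. If the canonical bundle of $Z$ is
topologically trivial, then the ideal $I\E$ is generated by two
elements.
\end{corollary}

\begin{proof}
(i) Let us recall why a holomorphic function $\varphi$ of finite order
on $Z$ extends to an element of $\E$. Given $z\in Z$, choose a finite
linear projection $\pi\colon Z\to\C^{n-2}$ which is unramified at $z$,
and a linear form $y$ separating $z$ from the other points of its fiber.
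Set
\[
Q(x,T)=\prod_{\pi(w)=x}(T-y(w)),\qquad
S(x,T)=\sum_{\pi(w)=x}\varphi(w)\,\frac{Q(x,T)}{T-y(w)},
\]
where points are counted with multiplicity. Then $S(\pi,y)\in\E$
restricts on $Z$ to $\varphi\cdot\partial_TQ(\pi,y)$. The polynomial
$\partial_TQ(\pi,y)$ does not vanish at $z$. Letting $z$ vary, one
concludes by Hilbert's Nullstellensatz.

\medskip\noindent(ii)
Choose a resolution $0\to P_1\to P_0\to I\to0$ by finitely generated
projective $\C[z]$-modules. The cokernel $\omega$ of $P_0^*\to P_1^*$ is
the canonical module of $Z$. By the Oka principle for line bundles
of~\cite{CG75}, a topologically trivial algebraic line bundle on $Z$ has
a nowhere vanishing holomorphic section which is of finite order
together with its inverse. Applying this to $\omega$ and using (i), we
get $\sigma\in\E\otimes\omega$ and $\sigma'\in\E\otimes\omega^{-1}$
whose product is represented by a function $\varphi\in\E$ equal to $1$
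on $Z$.

One has $|\varphi(z)|\geq1/2$ whenever
$\dist(z,Z)\leq\exp(-(2+|z|)^k)$, for $k$ large. By the \L ojasiewicz
inequality and Lemma~\ref{lem:corona}~(ii), $\varphi$ is a unit modulo
$I\E$. Hence $\sigma$ generates $\E\otimes\omega$.

\medskip\noindent(iii)
Lift $\sigma$ to a linear form on $\E\otimes P_1$. By (ii), the
resulting map
\[
\E\otimes P_1\to(\E\otimes P_0)\oplus\E
\]
has a surjective transpose. Its cokernel is thus projective of rank two,
and it maps onto $I\E$. It is free by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
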